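# Singular sheeting, hyperbolic unfoldings and Martin boundaries of stable minimal hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lohkamp proved that the regular part of an area-minimizing hypersurface has a Gromov hyperbolic conformal unfolding, and that the singular set is both its Gromov boundary and the Martin boundary of a large class of elliptic operators. We prove this for *stable* minimal hypersurfaces, with uniform constants. We also obtain a scale-invariant Hölder boundary Harnack estimate at the singular set. The main new ingredient is a sheeting theorem across singularities in all dimensions, previously known in ambient dimension eight.

## 1. Introduction

### 1.1 Setting

Throughout, $n\ge7$; in lower dimensions there are no singularities.

A *minimal hypersurface* in a Riemannian $(n+1)$-manifold $U$ is a smooth embedded hypersurface $M$ whose multiplicity-one varifold $[M]$ is stationary in $U$, and whose singular set $\Sigma=\overline M\setminus M$ satisfies $\mathcal H^{n-2}(\Sigma)=0$. Removable singularities are included in $M$. We write $|X|=\mathcal H^n(X)$. We call $M$ *stable* in a ball $B$ if
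$$\int(|A|^2+\operatorname{Ric}(\nu,\nu))f^2\le\int|\nabla f|^2\qquad\text{for all }f\in C^1_c(M\cap B).$$
Two-sidedness in $B$ is automatic, because $B\setminus\Sigma$ is simply connected.

We consider two classes.

* **(E)** $M\subset N=\mathbb R^{n+1}$ is connected, stable, not a hyperplane, and $|M\cap B_r(x)|\le\Lambda r^n$ for all balls. The *data* are $(n,\Lambda)$. Put $r_0=\infty$, $\widehat M=\overline M\cup\{\infty\}$ and $\widehat\Sigma=\Sigma\cup\{\infty\}$.
* **(C)** $M$ is a connected minimal hypersurface in a closed manifold $N$, is stable in every ball of radius $r_0$, and $|M|\le\Lambda$. We take $r_0$ small in terms of $N$. The *data* are $(N,r_0,\Lambda)$. Put $\widehat M=\overline M$ and $\widehat\Sigma=\Sigma$.

These classes contain the area minimizers of [L1], apart from hyperplanes. Class (E) also contains stable non-minimizing cones, such as the cone over $S^1\times S^5$. Class (C) contains every connected closed minimal hypersurface of finite index and every component of an Almgren–Pitts min–max hypersurface, since these are stable in a small ball about each point.

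The *regularity scale* is
$$\rho(x)=\sup\{r\le r_0:\ B_r(x)\Subset U\setminus\Sigma,\ \ |A|\le 1/r\text{ on }M\cap B_r(x)\},$$
with $\rho=0$ on $\Sigma$. It is 1-Lipschitz, and $1/\rho$ plays the role of Lohkamp's skin transform $\langle A\rangle$. Let $d_N$ be the ambient distance and $d$ the intrinsic distance of $M$. Put $D_r(p)=\{x\in M:d(x,p)<r\}$. The *unfolding* is $M$ with the distance $d_\rho$ of the metric $\rho^{-2}g_M$.

An operator $L=-a^{ij}\nabla_i\nabla_j+b^i\nabla_i+b_0$ on $M$ is *$(\kappa,\varepsilon)$-adapted* if:

* $a$ is locally Hölder, $b$ and $b_0$ are measurable, $\kappa^{-1}\le a\le\kappa$, and $\rho|b|+\rho^2|b_0|\le\kappa$;
* there is $w_0>0$ with $Lw_0\ge\varepsilon\rho^{-2}w_0$, where $0<\varepsilon\le 1$.

Solutions, subsolutions and supersolutions are taken in $W^{2,n}_{\rm loc}$. A solution $u\ge0$ *$L$-vanishes* on $Z\subset\widehat\Sigma$ if there is a positive supersolution $w'$ on the domain of $u$ such that $u/w'\to0$ at every point of $Z$.

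### 1.2 Previous results

For area minimizers, Lohkamp [L1] proved hyperbolicity of the unfolding and a boundary Harnack inequality, and identified $\widehat\Sigma$ with the Gromov and Martin boundaries. He used Ancona's theory [An]. He later extended this to almost minimizers [L2, L3, L4]; see also [KL]. In all these works, blow-ups are area-minimizing boundaries and so have multiplicity one. The boundary Harnack inequality there concerns global solutions on neighbourhoods defined by the unfolding. Quotients of solutions are shown to be continuous up to $\Sigma$, and Hölder continuity is left open in [L1, §4.2].

Stable hypersurfaces can converge with multiplicity [SS]. A priori, the sheets could then be joined by tiny necks near the singular set of the limit. Two results address this.

* Z. Wang [W, §3] showed that a stable hypersurface at a definite distance from higher multiplicity at scale one stays so at smaller scales. Under that hypothesis he derived a Harnack inequality of Bombieri–Giusti type [BG]. This controls the blow-ups of a fixed closed hypersurface. It gives neither constants depending only on the data nor control at infinity.
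* Y. Li and Z. Wang [LW, Appendix C] proved a singular sheeting theorem for $n=7$, answering [I, Question 4] in that dimension. Their proof uses the discreteness of the densities of stable cones in $\mathbb R^8$.

### 1.3 New results

Unless stated otherwise, constants depend only on the data.

**Theorem A (geometry).** *Let $M$ be in (E) or (C).*

1. *Any $x,y\in M$ are joined by a curve $\gamma\subset M$ of length at most $Cd(x,y)$ such that each $z\in\gamma$ is within arclength $C\rho(z)$ of an endpoint.*
2. *$d_N\le d\le C'd_N$, where $C'=C'(n,\Lambda)$ in (E) and $C'$ depends on $M$ in (C). In particular, the completion of $(M,d)$ is $\overline M$.*
3. *$(M,d_\rho)$ is complete, has bounded geometry and is $C$-hyperbolic. The identity extends to a homeomorphism from $\widehat M$ to its Gromov compactification.*

**Theorem B (potential theory).** *Let $M$ be in (E) or (C) with $\widehat\Sigma\neq\emptyset$, and let $L$ be $(\kappa,\varepsilon)$-adapted.*

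1. *There are $C,\alpha>0$, depending only on $\kappa,\varepsilon$ and the data, with the following property. Let $p\in\overline M$ and $0<r<r_0$. Let $u,v>0$ solve $Lu=Lv=0$ in $D_{Cr}(p)$ and $L$-vanish on $\{\xi\in\Sigma:d(\xi,p)<Cr\}$. Then*
$$\Big|\frac uv(x)-\frac uv(y)\Big|\le C\Big(\frac{d(x,y)}r\Big)^{\alpha}\inf_{D_r(p)}\frac uv\qquad\text{for }x,y\in D_r(p).$$
2. *The identity extends to a homeomorphism from $\widehat M$ to the Martin compactification of $(M,L)$. Every point of $\widehat\Sigma$ is minimal.*

**Theorem C (Poincaré and Hardy inequalities).** *Let $M$ be in (E) or (C). For $p\in M$, $r<r_0$ and $f\in C^1(M)$,*
$$\inf_{a\in\mathbb R}\int_{D_r(p)}|f-a|\le Cr\int_{D_{Cr}(p)}|\nabla f|.$$
*For $f\in C_c^1(M)$ we have $\int\rho^{-2}f^2\le C\int|\nabla f|^2$ in (E), and $\int\rho^{-2}f^2\le C\int(|\nabla f|^2+f^2)$ in (C).*

Theorem C supplies adapted operators, because a nonnegative Schrödinger form has a positive supersolution. In (E), stability shows that $-\Delta-\tau|A|^2$ is adapted for every $\tau<1$. This includes the Laplacian and the conformal Laplacian. In (C), a partition of unity gives the same after adding a large constant.

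All of this rests on the next theorem.

**Theorem D (singular sheeting).** *There is $\delta_n>0$ with the following property. Let $g_j\to g$ smoothly on $B_2\subset\mathbb R^{n+1}$, with $\|g_j-g_{\rm Eucl}\|_{C^2}\le\delta_n$. Let $M_j$ be stable minimal hypersurfaces in $(B_2,g_j)$ with $[M_j]\to V$. List the components of $\operatorname{reg}V$ that meet $B_1$ as $P_1,\dots,P_m$, each repeated according to its multiplicity. Then for large $j$,*
$$M_j\cap B_{1/4}=M_j^1\sqcup\dots\sqcup M_j^m,$$
*where the $M_j^a$ are unions of components, have disjoint closures in $B_{1/4}$, and satisfy $[M_j^a]\to[P_a]$ in $B_{1/4}$.*

**Corollary E.** *Every nonzero varifold limit of hypersurfaces in (E) with fixed $\Lambda$ has multiplicity one and connected regular part. This applies in particular to all tangent cones at infinity.*

Theorems A and B extend the main results of [L1] from minimizing to stable hypersurfaces. To my knowledge, the estimate in B(1) is new even for minimizers. Theorem D removes the dimension restriction in [LW] and assumes nothing about the singularities of $V$. Almost minimizers that are not minimal are not treated here.

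Stability in (E) cannot be weakened to index one. The catenoid has two ends, so it violates A(3), and its blow-downs violate Theorem D.

## 2. Preliminaries

We use the following known facts.

**(F1) Components.** For open $U'\subset U$, every union $M'$ of components of $M\cap U'$ is stationary in $U'$, by cutting off near $\Sigma$. Monotonicity gives $|M'\cap B_r(x)|\ge cr^n$ for $x\in\overline{M'}$ and small balls $B_r(x)\subset U'$. So the components are locally finite in $U'$. Monotonicity also gives $|M\cap B_r|\le Cr^n$ in (C).

**(F2) Compactness** ([SS]; see [DT, Theorem 1.3] for varying metrics). Stable minimal hypersurfaces with locally bounded area, in smoothly converging metrics, subconverge to a varifold $V=\sum m_P[P]$. Here $P$ runs over the components of a stable minimal hypersurface $\operatorname{reg}V$ whose singular set has dimension at most $n-7$. Near each point of $P$, the hypersurfaces eventually consist of $m_P$ disjoint graphs converging smoothly to $P$.

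**(F3) Maximum principle** ([I, Theorem A]; see also [Wi]). If the supports of two stationary integral $n$-varifolds in an $(n+1)$-manifold meet in an $\mathcal H^{n-2}$-null set, they are disjoint. Hence distinct components of $M\cap U'$ have disjoint closures in $U'$.

**(F4) Sobolev inequality** [MS]. Put $2^*=2n/(n-2)$. For metrics as in Theorem D and $f\in W^{1,2}$ compactly supported in $M$,
$$\|f\|_{2^*}^2\le C(n)\int(|\nabla f|^2+f^2).$$

**(F5) Local graphs.** There is $c_0\in(0,\frac1{10})$ such that $D_{4c_0\rho(z)}(z)$, rescaled by $1/\rho(z)$, is a graph with small gradient and uniformly bounded derivatives. Put $Q(z)=D_{c_0\rho(z)}(z)$.

We need an elementary version of a known type of estimate; compare [NV].

**Lemma 2.1.** *Let $4r\le r_0$ and let $M$ be stable in $B_{4r}(x)$, with $|M\cap B_t(y)|\le\Lambda t^n$ for all $B_t(y)\subset B_{4r}(x)$. Then*
$$|M\cap B_r(x)\cap\{\rho<s\}|\le Cs^6r^{n-6}\qquad\text{for all }s>0.$$
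*The constant depends on $\Lambda$ and on a compact ambient region containing $B_{4r}(x)$. In $\mathbb R^{n+1}$ it depends only on $n,\Lambda$.*

*Proof.* We claim there is $\theta>0$ such that $M\cap B_r(x)\cap\{\rho<\theta r\}$ can always be covered by finitely many balls $B_{r_i}(x_i)$ with
$$x_i\in\overline{B_r(x)},\qquad r_i\le r/2,\qquad \sum r_i^{n-6}\le r^{n-6}.$$
Otherwise take counterexamples with $\theta_j\to0$, rescale to $r=1$ and apply (F2). The singular set of the limit in $\overline{B_1}$ is compact and $\mathcal H^{n-6}$-null. So it is covered by finitely many balls $B_{r_i/2}(x_i)$ with $x_i,r_i$ as above. On the rest of $\overline{B_1}$, smooth convergence bounds the regularity scales from below. This is a contradiction.

Since $B_{4r_i}(x_i)\subset B_{4r}(x)$, we may apply the claim repeatedly to every ball of radius at least $s/\theta$. After finitely many steps, $M\cap B_r(x)\cap\{\rho<s\}$ is covered by balls with $r_i<s/\theta$ and $\sum r_i^{n-6}\le r^{n-6}$. Its area is therefore at most $\Lambda(s/\theta)^6r^{n-6}$. ∎

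For any fixed stable $M$, the cutoffs $\zeta_s=\min\{1,(\rho/s-1)_+\}$ vanish near $\Sigma$ and tend to $1$ on $M$. By the lemma, for compact $K\subset U$,
$$\int_{M\cap K}(1+\rho^{-2})|\nabla\zeta_s|^2=O(s^2)\qquad(s\to0).\tag{2.1}$$

## 3. An almost disconnected stable hypersurface is disconnected

In this section $M$ is stable in $(B_2,g)$, where $g$ is smooth and $\|g-g_{\rm Eucl}\|_{C^2}\le\delta_n$. Constants depend only on $n$. No area bound is assumed.

The first lemma combines Bochner's formula with stability, an idea of Schoen–Yau [SY] also used in [CSZ].

**Lemma 3.1.** *Let $R\le1$, and let $v\in W^{1,2}(M\cap B_R)$ have $v$ and $\Delta v$ bounded. For Lipschitz $\phi$ with compact support in $B_R$,*
$$\|\phi\nabla v\|_{2^*}^2\le CJ,\qquad J:=\int\phi^2(\Delta v)^2+(|\nabla\phi|^2+\phi^2)|\nabla v|^2 .$$

*Proof.* We have $v\in W^{2,q}_{\rm loc}$ for all finite $q$. Suppose first that $\phi$ vanishes near $\Sigma$, and put $I=\int\phi^2|\nabla^2v|^2$. The integrated Bochner formula, valid by approximation, is
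$$I=\int\phi^2(\Delta v)^2-\phi^2\operatorname{Ric}_M(\nabla v,\nabla v)+2\phi\,\Delta v\,\langle\nabla\phi,\nabla v\rangle-2\phi\,\nabla^2v(\nabla\phi,\nabla v).$$
Since $A$ is trace-free, the Gauss equation gives $-\operatorname{Ric}_M\le\frac{n-1}n|A|^2+C$. Stability, tested with $\phi|\nabla v|$, gives
$$\int|A|^2\phi^2|\nabla v|^2\le I+2\sqrt{IJ}+CJ.$$
Thus $I\le\frac{n-1}nI+C\sqrt{IJ}+CJ$, and so $I\le CJ$. Now apply (F4) to $\phi|\nabla v|$.

For general $\phi$, apply this to $\phi\zeta_s$. By (F5) and the interior gradient estimate, $\rho|\nabla v|$ is bounded on $\operatorname{spt}\phi$. Hence $\int\phi^2|\nabla\zeta_s|^2|\nabla v|^2\to0$ by (2.1). Fatou's lemma finishes the proof. ∎

Put $\beta(\tau)=\min\{\tau,1-\tau\}$ for $\tau\in[0,1]$.

**Proposition 3.2.** *There is $\varepsilon_n>0$ with the following property. If $u\in W^{1,2}(M\cap B_1;[0,1])$ and*
$$\mathcal E:=\int_{M\cap B_1}|\nabla u|^2+\beta(u)^2\le\varepsilon_n,$$
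*then there is a locally constant $\chi:M\cap B_{1/2}\to\{0,1\}$ with $\int_{M\cap B_{1/2}}(u-\chi)^2\le C\mathcal E$.*

*Proof.* We alternately smooth and threshold $u$ at decreasing scales, and close with a De Giorgi-type iteration. For $2t<R\le1$ put
$$F(u,R,t)=\int_{M\cap B_R}|\nabla u|^2+t^{-2}\beta(u)^2.$$

*One step.* Write $F=F(u,R,t)$. We construct $u'\in W^{1,2}(M\cap B_R;[0,1])$ with
$$\|u'-u\|_{L^2(M\cap B_R)}\le4t\sqrt F,\qquad F(u',R-2t,t/2)\le C_1(t^{2-n}F)^{2/n}F.\tag{3.1}$$

Let $v$ minimize $\int|\nabla v|^2+t^{-2}(v-u)^2$ over $W^{1,2}(M\cap B_R)$. Truncation shows $0\le v\le1$. Comparison with $u$ shows
$$\int|\nabla v|^2+t^{-2}(v-u)^2\le F.$$
The function $\Delta v=t^{-2}(v-u)$ is bounded, and $\int(\Delta v)^2\le t^{-2}F$. Choose a cutoff $0\le\phi\le1$ compactly supported in $B_R$, with $\phi=1$ on $B_{R-2t}$ and $|\nabla\phi|\le C/t$. Lemma 3.1 gives
$$\|\phi\nabla v\|_{2^*}^2\le Ct^{-2}F.\tag{3.2}$$

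Let $\Phi$ equal $0$ on $[0,\frac13]$, equal $1$ on $[\frac23,1]$, and be affine in between. Put $u'=\Phi(v)$. Since $|\Phi(\tau)-\tau|\le\beta(\tau)$, we have $|u'-u|\le3|v-u|+\beta(u)$. This gives the first estimate in (3.1).

Both $\nabla u'$ and $\beta(u')$ vanish almost everywhere outside $T=\{\frac13<v<\frac23\}$, and
$$|T|\le9\int\beta(v)^2\le18\int\big(\beta(u)^2+(v-u)^2\big)\le36t^2F.$$
By (2.1), (F4) applies to the bounded function $\phi\beta(u')$. It gives
$$\|\phi\beta(u')\|_{2^*}^2\le C(F+t^{-2}|T|)\le CF.\tag{3.3}$$
Hölder's inequality on $T$, with (3.2) and (3.3), now yields
$$F(u',R-2t,t/2)\le|T|^{2/n}\big(9\|\phi\nabla v\|_{2^*}^2+4t^{-2}\|\phi\beta(u')\|_{2^*}^2\big)\le C(t^2F)^{2/n}t^{-2}F.$$
This is the second estimate in (3.1).

*Iteration.* Put $t_k=2^{-k-3}$ and $R_k=\frac12+2^{-k-1}$, so that $R_{k+1}=R_k-2t_k$. Let $u_0=u$, $u_{k+1}=u_k'$ and $F_k=F(u_k,R_k,t_k)$. Then $F_0\le64\mathcal E$. Choose $\varepsilon_n$ so that $C_1(t_0^{2-n}F_0)^{2/n}\le2^{-n}$.

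By induction, $F_k\le2^{-nk}F_0$. Indeed, this bound implies $t_k^{2-n}F_k\le t_0^{2-n}F_0$, and then (3.1) gives $F_{k+1}\le2^{-n}F_k$.

Hence $u_k$ converges in $L^2(M\cap B_{1/2})$ to some $\chi$ with $\|\chi-u\|_2\le C\sqrt{\mathcal E}$. Also $\nabla u_k\to0$ and $\beta(u_k)\to0$ in $L^2$. So $\chi$ is locally constant with values in $\{0,1\}$. ∎

## 4. Proof of Theorem D

Let $M_\infty=\operatorname{reg}V$ and fix $\eta>0$. By (2.1), there is a cutoff $\zeta=\zeta_s$ on $M_\infty$ with
$$\int_{M_\infty\cap B_{3/2}}|\nabla\zeta|^2+|\{\zeta<1\}\cap B_{3/2}|<\eta.$$
Choose an open $\Omega\Subset M_\infty$ containing $\operatorname{spt}\zeta\cap\overline{B_{3/2}}$.

Since $M_\infty$ is two-sided and $M_j$ is embedded, the local graphs in (F2) can be ordered by height. For large $j$ they therefore form disjoint global normal graphs $\Gamma_j^a\subset M_j$ over $\Omega\cap P_a$, for $a=1,\dots,m$.

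On $M_j\cap B_1$, let $u_j^a$ be the lift of $\zeta$ on $\Gamma_j^a$ and zero elsewhere. These functions are locally Lipschitz and satisfy
$$\sum_au_j^a\le1,\qquad\limsup_j\int_{M_j\cap B_1}|\nabla u_j^a|^2+\beta(u_j^a)^2\le\eta.$$
The weighted varifolds $u_j^a[M_j]$ converge to $\zeta[P_a]$ in $B_1$.

Now let $\eta=\eta_j\to0$ slowly. Then the energies tend to zero and $u_j^a[M_j]\to[P_a]$ in $B_1$. Since $V=\sum_a[P_a]$ in $B_1$,
$$\int_{M_j\cap B_{1/2}}\Big(1-\sum_au_j^a\Big)\to0.$$
Proposition 3.2 gives locally constant $\chi_j^a:M_j\cap B_{1/2}\to\{0,1\}$ with $\|\chi_j^a-u_j^a\|_2\to0$. Thus $\chi_j^a[M_j]\to[P_a]$ in $B_{1/2}$.

The set $\{\sum_a\chi_j^a\ne1\}$ is a union of components of $M_j\cap B_{1/2}$, and its area tends to zero. By (F1), it misses $B_{1/4}$ for large $j$. Put $M_j^a=\{\chi_j^a=1\}\cap B_{1/4}$. The closures are disjoint by (F3). ∎

We will use the theorem in the following rescaled form.

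**(★)** *Suppose $[M_j]\to V$ in $B_{8R}$, under the rescaled hypotheses of Theorem D, and let $Z_j\subset M_j\cap B_R$ be connected. Along a subsequence, there are a component $P$ of $\operatorname{reg}V\cap B_{8R}$ and unions of components $M_j'\supset Z_j$ of $M_j\cap B_R$ such that $[M_j']\to[P]$ in $B_R$.*

By (F2), $M_j'$ is then a single graph near each compact subset of $P\cap B_R$.

## 5. Proof of Theorem A

Let $W_r(x)$ be the component of $M\cap B_r(x)$ containing $x$. Let $\sigma(x,y)$ be the infimum of the ambient diameters of curves in $M$ from $x$ to $y$. Then $\sigma$ is a metric, $d_N\le\sigma\le d$, and $\sigma(x,\cdot)<2r$ on $W_r(x)$. Put $R_*=\operatorname{diam}N\in(0,\infty]$.

For $r\le r_0$, (F1) gives $|W_{r/4}(x)|\ge cr^n$. So Lemma 2.1 provides a point $x_r\in M$ with
$$\sigma(x,x_r)\le r,\qquad\rho(x_r)\ge c_1r.\tag{5.1}$$
After decreasing $c_1$, this holds for all finite $r\le R_*$. We choose $x_r=x$ whenever $\rho(x)\ge c_1r$.

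**Lemma 5.1 (links).** *For each $T\ge1$ there is $C_T$ with the following property. If $\sigma(x,y)\le Tt$ and $\rho(x),\rho(y)\ge t$, then $x$ and $y$ are joined in $M$ by a curve of length at most $C_Tt$ on which $\rho\ge t/C_T$.*

*Proof.* We first prove this in (E), and in (C) for $t\le t_0(T)$. If that fails, there are counterexamples $M_j,x_j,y_j,t_j$ for the constant $j$, with $t_j\to0$ in (C). Rescale so that $t_j=1$ and $x_j=0$. Along a subsequence, $[M_j]\to V$ in $\mathbb R^{n+1}$ and $y_j\to y$. The points $0$ and $y$ are regular points of $V$, because the $M_j$ are smooth and embedded with bounded curvature and area near them.

Join $x_j$ to $y_j$ by a curve $Z_j\subset M_j\cap B_{T+1}$. By (★) with $R=T+2$ and (F1), the points $0$ and $y$ lie in one component of $\operatorname{reg}V$. Join them there by a smooth path $\gamma$.

Apply (★) again, with $R$ so large that $\gamma\subset B_R$. Near $\gamma$, the resulting $M_j'$ is a single graph, and it contains $x_j$ and $y_j$. Lifting $\gamma$ to this graph gives curves from $x_j$ to $y_j$ of bounded length, along which $\rho$ is bounded below. This is a contradiction.

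It remains to treat $t_0(T)<t\le r_0$ in (C). Fix $s\le r_0$ with $c_1s\le\min\{t_0(T),t_0(4/c_1)\}$. By (F1), a maximal $s$-separated set for $\sigma$ has at most $Cs^{-n}$ points. As $M$ is connected, there is a chain $x=z^0,\dots,z^l=y$ with $l\le Cs^{-n}$ and $\sigma(z^i,z^{i+1})\le2s$. Join consecutive points $z^i_s$ using the case already proved, at scale $c_1s$. Since $x_s=x$ and $y_s=y$, this gives the required curve. ∎

### Uniformity

Let $r=\sigma(x,y)$ and $t_k=2^{-k}r$. Use Lemma 5.1 to join $x_r$ to $y_r$, each $x_{t_{k+1}}$ to $x_{t_k}$, and each $y_{t_{k+1}}$ to $y_{t_k}$. A link of index $k$ has length at most $Ct_k$, and $\rho\ge t_k/C$ on it. On the side of $x$, only indices with $c_1t_k>\rho(x)$ are needed, and likewise for $y$.

The concatenation $\gamma$ has length at most $Cr$. A point on a link of index $k$ is within arclength $Ct_k$ of an endpoint. This proves A(1) and also
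$$\sigma\le d\le C\sigma.\tag{5.2}$$
Each link has bounded $d_\rho$-length. Counting the links gives
$$\int_\gamma\frac{ds}\rho\le C(1+J(x,y)),\qquad J(x,y):=\log\Big(1+\frac{d(x,y)}{\min\{\rho(x),\rho(y)\}}\Big).\tag{5.3}$$

### Intrinsic and ambient distance

**Lemma 5.2.** *There is $\theta>0$ such that if $8R\le r_0$, $y\in W_R(x)$ and $d_N(x,y)\le\theta R$, then $y\in W_{R/2}(x)$.*

*Proof.* Otherwise, rescale counterexamples so that $R=1$, $x_j=0$ and $y_j\to0$. By (F2) and (★), both points lie in some $M_j'$ with $[M_j']\to[P]$ in $B_1$. By (F1) and (F3), there is $s\in(0,\frac14)$ such that $P\cap B_{2s}$ lies in a single component $P_0$ of $P\cap B_{1/2}$.

Given $\eta>0$, choose a connected open $\Omega\Subset P_0$ with $|(P\cap B_{2s})\setminus\Omega|<\eta$. The convergence has multiplicity one. So for large $j$, the set $M_j'\cap B_{1/2}$ contains a connected graph $\Gamma_j$ over $\Omega$ with $|(M_j'\cap B_s)\setminus\Gamma_j|<\eta$.

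The components of $M_j\cap B_{1/2}$ through $x_j$ and $y_j$ lie in $M_j'$. By (F1), each has area at least $cs^n$ in $B_s$. For $\eta<cs^n$ both meet $\Gamma_j$, so they coincide. This is a contradiction. ∎

Suppose $y\in W_R(x)$ for some $R\le r_0/8$. Halving $R$ as long as the lemma applies gives $\sigma(x,y)\le2d_N(x,y)/\theta$.

In (E), such an $R$ always exists, because $M$ is connected. In (C), (F1), (F3) and compactness of $\overline M$ give $s_M>0$ such that $y\in W_{r_0/8}(x)$ whenever $d_N(x,y)<s_M$. For the remaining pairs, use $\sigma\le R_*$. With (5.2), this proves A(2).

*Proof of Corollary E.* Let $[M_j]\to V$. By A(2), $M_j\cap B_R$ lies in a connected subset of $M_j\cap B_{CR}$. By (★), $V=[P]$ in $B_R$ for a connected $P\subset\operatorname{reg}V$. Since $R$ is arbitrary, the claim follows. ∎

### Hyperbolicity

Since $\rho$ is 1-Lipschitz, integration along curves gives $d_\rho\ge J$. So $d_\rho$-bounded sets are relatively compact in $M$, and $(M,d_\rho)$ is complete and geodesic. By (F5), its balls of a fixed radius are uniformly bi-Lipschitz to Euclidean domains. This is bounded geometry in the sense of [L1].

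Following the cone construction of Bonk–Schramm [BS], put
$$\ell(x,y)=d(x,y)+\max\{\rho(x),\rho(y)\},\qquad h(x,y)=2\log\frac{\ell(x,y)}{\sqrt{\rho(x)\rho(y)}}.$$
We have $\ell(x,y)+\rho(z)\le\ell(x,z)+\ell(z,y)$. Both terms on the right are at least $\rho(z)$, so $\rho(z)\ell(x,y)\le\ell(x,z)\ell(z,y)$. Thus $h$ is a metric. The triangle inequality for $\ell$ also gives
$$\ell(x,y)\ell(z,z')\le4\max\{\ell(x,z)\ell(y,z'),\ \ell(x,z')\ell(y,z)\}.$$
For example, if $\ell(x,z)$ is the smallest of the four factors on the right, then $\ell(x,y)\le2\ell(y,z)$ and $\ell(z,z')\le2\ell(x,z')$. So $h$ satisfies Gromov's four-point condition with an absolute constant. By [BS, Theorem 4.1], $(M,h)$ embeds isometrically in a geodesic space $Y$ with the same hyperbolicity constant.

The Lipschitz property of $\rho$ gives $J\le h\le4J$. By (5.3) and $d_\rho\ge J$, the map $(M,d_\rho)\to Y$ is a quasi-isometric embedding with controlled constants. Hence $(M,d_\rho)$ is $C$-hyperbolic. Moreover, by stability of quasi-geodesics, Gromov products for $d_\rho$ and $h$ tend to infinity simultaneously [BH, III.H.1.7 and 1.9]. For a base point $o$,
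$$(x|y)^h_o=\log\frac{\ell(x,o)\,\ell(y,o)}{\ell(x,y)\,\rho(o)}.$$
Let $x_i\to\xi$ and $y_i\to\xi'$ in $\widehat M$. By A(2) and the triangle inequality for $\ell$, this expression tends to infinity if $\xi=\xi'\in\widehat\Sigma$, and stays bounded otherwise. So $\widehat M$ is the Gromov compactification. ∎

## 6. Proof of Theorem C

Let $\sigma(x,p)\le r\le R_*$ and $t_k=2^{-k}r$. For a small fixed $c$, let $a_k$ be the mean of $f$ on $D_{ct_k}(x_{t_k})$, and let $a$ be its mean on $D_{cr}(p_r)$. Then $a_k\to f(x)$.

Cover the link from $x_{t_k}$ to $x_{t_{k+1}}$ by a chain of boundedly many overlapping balls of radius comparable to $t_k$ on which (F5) applies. The Euclidean Poincaré inequality gives
$$|a_k-a_{k+1}|\le Ct_k^{1-n}\int_{D_{Ct_k}(x)}|\nabla f|.$$
The link from $x_r$ to $p_r$ bounds $|a_0-a|$ in the same way. Summing,
$$|f(x)-a|\le C\int_{D_{Cr}(p)}|\nabla f(y)|\,d(x,y)^{1-n}\,dy.\tag{6.1}$$
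Integrating over $x\in D_r(p)$ and using $|D_t|\le Ct^n$ proves the Poincaré inequality.

For $1<q<6$, Lemma 2.1 gives $\int_{D_t(x)}\rho^{-q}\le Ct^{n-q}$. In (C), the case of large $t$ follows by covering. Splitting $M$ into $D_{\rho(x)/2}(x)$ and dyadic shells, we obtain
$$\int_M\rho(y)^{-q}d(x,y)^{1-n}\,dy\le C\rho(x)^{1-q}.$$
The cases $q=2$ and $q=3$ are the two hypotheses of Schur's test for the kernel $\rho(x)^{-1}d(x,y)^{1-n}$, with test function $\rho^{-2}$. So this kernel defines a bounded operator on $L^2(M)$.

Now let $f\in C^1_c(M)$ and divide (6.1) by $\rho(x)$. In (E), let $r\to\infty$, so that $a\to0$. In (C), take $r=R_*$ and use $|a|\le C\|f\|_2$ and $\int\rho^{-2}\le C$. The Hardy inequalities follow. ∎

## 7. Proof of Theorem B

Constants may now also depend on $\kappa$ and $\varepsilon$. We follow the classical scheme of a Carleson estimate and a box argument [BB, Ai]. Ancona's weak coercivity condition [An] supplies the decay near the boundary.

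Because $w_0$ exists, $L$ and $L-\varepsilon\rho^{-2}$ satisfy the maximum principle on relatively compact domains of $M$ [BNV]. Their nonnegative solutions satisfy a uniform Harnack inequality on the balls $Q(z)$ and on smaller balls [GT, Chapter 9]. Since $M$ is noncompact, exhaustion gives a function $w>0$ on $M$ with
$$Lw=\varepsilon\rho^{-2}w.$$

**Lemma 7.1.** *There is $\eta>0$ such that, if $Lz\le0$ near $\overline{Q(x)}$ and $z(x)>0$, then*
$$\max_{\overline{Q(x)}}\frac zw\ge(1+\eta)\frac zw(x).$$

*Proof.* Choose $\psi\in C^2_c(Q(x))$ with $\psi(x)=1$ and $|L\psi|\le C\rho(x)^{-2}$. By Harnack's inequality for $w$, the function $\tilde w=w-\eta w(x)\psi$ is a supersolution for small $\eta$. Let $\lambda>0$ be the maximum in the statement. Then $z\le\lambda\tilde w$ on $\partial Q(x)$, hence in $Q(x)$. So $z(x)\le\lambda(1-\eta)w(x)$. ∎

Let $p\in\overline M$ and $r\le R_*$. By (5.1) and (5.2), there is a *base point* $q\in D_r(p)$ with $\rho(q)\ge cr$.

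**Proposition 7.2.** *There are $C_0,C$ with the following property. Let $u,v\ge0$ be solutions in $D_{C_0r}(p)$, and let $u$ $L$-vanish on $\{\xi\in\Sigma:d(\xi,p)<C_0r\}$. Then on $D_r(p)$,*
$$u\le C\frac{u(q)}{w(q)}\,w\qquad\text{and}\qquad v(q)\,u\le Cu(q)\,v.$$

*Proof.* Rescale to $r=1$. Write $D_R=D_R(p)$ and $\bar\rho=\min\{\rho,1\}$. For $C_0$ large, the curves of A(1) from $q$ to points of $D_5$ stay in $D_{C_0-1}$. Harnack chains along them, together with (5.3), give $\mu>0$ such that
$$C^{-1}\bar\rho^{\,\mu}f(q)\le f\le C\bar\rho^{\,-\mu}f(q)\quad\text{on }D_5,\qquad f\in\{u,v,w\}.\tag{7.1}$$
If $u(q)=0$, both claims follow from (7.1). If $v(q)=0$, the second is trivial. So normalize $u(q)=w(q)=1$, and in Step 2 also $v(q)=1$.

*Step 1: $u\le Tw$ on $D_3$ for a controlled $T$.* Let $w'$ be the supersolution in the definition of $L$-vanishing, and put $z=u-\tau w'$ for $\tau>0$. Then $Lz\le0$, and $z/w\le C_2\bar\rho^{\,-2\mu}$ on $D_5$ by (7.1). Choose $T$ so large that
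$$\sum_{i\ge0}\big(C_2T^{-1}(1+\eta)^{-i}\big)^{1/(2\mu)}<1.$$
Suppose $(z/w)(x_0)\ge T$ for some $x_0\in D_3$. Lemma 7.1 inductively produces points $x_i\in D_4$ with
$$\frac zw(x_i)\ge(1+\eta)^iT,\qquad d(x_i,x_{i+1})\le\rho(x_i)\le\big(C_2T^{-1}(1+\eta)^{-i}\big)^{1/(2\mu)}.$$
They converge to a point of $\Sigma$ within distance $4$ of $p$. But $z<0$ near that point, a contradiction. Letting $\tau\to0$ completes Step 1.

*Step 2: $u\le2Sv$ on $D_2$ for a controlled $S$.* By (7.1), $v\ge c_2\bar\rho^{\,2\mu}w$ on $D_5$. Fix an integer $m$ with $(1+\eta)^m\ge4$. Put
$$\delta_i=\Big(\frac{2^{-i}T}{c_2S}\Big)^{1/(2\mu)},\qquad R_0=3,\qquad R_{i+1}=R_i-m\delta_i,\qquad z_i=u-2S(1-2^{-i})v.$$
Choose $S$ so large that $m\sum\delta_i<1$. We claim that $z_i\le4^{-i}Tw$ on $D_{R_i}$. For $i=0$ this is Step 1.

Assume the claim for $i$. Since $z_{i+1}=z_i-2^{-i}Sv$, we have $\rho<\delta_i$ at every point of $D_{R_i}$ where $z_{i+1}>0$. Suppose $z_{i+1}>4^{-i-1}Tw$ at some point of $D_{R_{i+1}}$. Starting there, apply Lemma 7.1 to $z_{i+1}$ a total of $m$ times. Each step moves less than $\delta_i$. We reach a point of $D_{R_i}$ where $z_i\ge z_{i+1}>4^{-i}Tw$, a contradiction.

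This proves the claim. Letting $i\to\infty$ completes Step 2. ∎

### Proof of B(1)

If $u\ge0$ and $v>0$ both $L$-vanish, Proposition 7.2 applies in both directions and gives
$$\sup_{D_r(p)}u/v\le C_3\inf_{D_r(p)}u/v.\tag{7.2}$$
Now use Moser's oscillation argument. Take the constant in B(1) larger than $2C_0$, so that (7.2) holds on $D_{2r}(p)$.

For $x\in D_r(p)$ and $t\le r$, let $m_t^-$ and $m_t^+$ be the infimum and supremum of $u/v$ on $D_t(x)$. The functions $u-m_t^-v$ and $m_t^+v-u$ are nonnegative $L$-vanishing solutions there. Apply (7.2) to their quotients by $v$ and add the results. This gives
$$\operatorname*{osc}_{D_{t/C_0}(x)}\frac uv\le\frac{C_3-1}{C_3+1}\operatorname*{osc}_{D_t(x)}\frac uv.$$
Iterating, and using (7.2) on $D_{2r}(p)$, proves B(1). ∎

### Proof of B(2)

We use two observations.

**(O1)** *If a nonnegative solution satisfies $u\le Cw$ near $\xi\in\widehat\Sigma$, then $u/w\to0$ at $\xi$.* Indeed, $\overline{Q(x)}\to\xi$ in $\widehat M$ as $x\to\xi$. By Lemma 7.1, the finite number $\lambda=\limsup_{x\to\xi}u/w$ satisfies $\lambda\ge(1+\eta)\lambda$.

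**(O2)** *Let $\Omega\subset M$ be open and $Lz\le0$ in $\Omega$. Suppose $z\le0$ on $\partial\Omega\cap M$, and $\limsup z/w\le0$ at each point of $\widehat\Sigma$ in the closure of $\Omega$. Then $z\le0$.* Indeed, for $\tau>0$ the set $\{z>\tau w\}$ is relatively compact in $M$, so it is empty by the maximum principle.

Let $G$ be the minimal Green function, the increasing limit of the Dirichlet Green functions of an exhaustion [An, §1]. The maximum principle gives $G(\cdot,y)\le C_yw$ outside a compact neighbourhood of $y$. By (O1), $G(\cdot,y)/w\to0$ on $\widehat\Sigma$.

Fix $o\in M$ and put $K_y=G(\cdot,y)/G(o,y)$. For $\xi\in\widehat\Sigma$, let $\mathcal K_\xi$ be the cone of nonnegative solutions $u$ on $M$ with $u/w\to0$ at every point of $\widehat\Sigma\setminus\{\xi\}$.

*Limits of $K_{y_j}$ as $y_j\to\xi$ lie in $\mathcal K_\xi$.* Subsequential limits exist by Harnack's inequality. Let $p\in\overline M\setminus\{\xi\}$. The first estimate of Proposition 7.2 bounds $K_{y_j}/w$ near $p$, uniformly for large $j$. In (E) with $\xi\ne\infty$, compactness then gives a uniform bound on a large sphere $\{d(o,\cdot)=R\}$, and (O2) extends it to the exterior. Pass to the limit and apply (O1).

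*The cone $\mathcal K_\xi$ is a single ray.* Let $u,v\in\mathcal K_\xi$ with $u(o)=v(o)=1$. If $\xi\in\Sigma$, put
$$S_r=\{x\in M:d(x,\xi)=r\},\qquad\Omega_r=\{x\in M:d(x,\xi)>r\},$$
with $r$ small. If $\xi=\infty$, put $S_r=\{x\in M:d(x,o)=r\}$ and $\Omega_r=D_r(o)$, with $r$ large.

For $x\in S_r$, (7.2) compares $(u/v)(x)$ with the value of $u/v$ at a base point of $D_{r/(2C_0)}(x)$. Any two such base points have $\rho\ge cr$ and are at distance at most $Cr$. Lemma 5.1 and Harnack's inequality therefore give
$$\sup_{S_r}u/v\le C\inf_{S_r}u/v,$$
with $C$ independent of $r$. By (O2), the values of $u/v$ on $\Omega_r$ lie between this infimum and supremum. The sets $\Omega_r$ contain $o$ and exhaust $M$, so $C^{-1}\le u/v\le C$ on $M$.

Put $\lambda=\inf u/v$. Then $u-\lambda v\in\mathcal K_\xi$. If this function were nonzero, it would be positive and hence at least $cv$ for some $c>0$. That contradicts the definition of $\lambda$. So $u=v$.

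*Conclusion.* As $y\to\xi$, the function $K_y$ converges to the unique $K_\xi\in\mathcal K_\xi$ with $K_\xi(o)=1$. So the identity extends to a continuous surjection from $\widehat M$ onto the Martin compactification. It is injective, because (O2) with $\Omega=M$ gives $\mathcal K_\xi\cap\mathcal K_{\xi'}=\{0\}$ for $\xi\ne\xi'$. By compactness it is a homeomorphism. Finally, any solution $0\le v\le K_\xi$ lies in $\mathcal K_\xi$, so $K_\xi$ is minimal. ∎

## References

* [Ai] H. Aikawa, *Boundary Harnack principle and Martin boundary for a uniform domain*, J. Math. Soc. Japan 53 (2001).
* [An] A. Ancona, *Negatively curved manifolds, elliptic operators, and the Martin boundary*, Ann. of Math. 125 (1987).
* [BB] R. Bass, K. Burdzy, *A boundary Harnack principle in twisted Hölder domains*, Ann. of Math. 134 (1991).
* [BG] E. Bombieri, E. Giusti, *Harnack's inequality for elliptic differential equations on minimal surfaces*, Invent. Math. 15 (1972).
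* [BH] M. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.
* [BNV] H. Berestycki, L. Nirenberg, S. R. S. Varadhan, *The principal eigenvalue and maximum principle for second-order elliptic operators in general domains*, Comm. Pure Appl. Math. 47 (1994).
* [BS] M. Bonk, O. Schramm, *Embeddings of Gromov hyperbolic spaces*, Geom. Funct. Anal. 10 (2000).
* [CSZ] H.-D. Cao, Y. Shen, S. Zhu, *The structure of stable minimal hypersurfaces in $\mathbb R^{n+1}$*, Math. Res. Lett. 4 (1997).
* [DT] C. De Lellis, D. Tasnady, *The existence of embedded minimal hypersurfaces*, arXiv:0905.4192.
* [GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer.
* [I] T. Ilmanen, *A strong maximum principle for singular minimal hypersurfaces*, Calc. Var. 4 (1996).
* [KL] M. Kemper, J. Lohkamp, *Potential theory on Gromov hyperbolic spaces*, arXiv:2203.16447.
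* [L1] J. Lohkamp, *Hyperbolic geometry and potential theory on minimal hypersurfaces*, arXiv:1512.08251.
* [L2] J. Lohkamp, *Hyperbolic unfoldings of minimal hypersurfaces*, Anal. Geom. Metr. Spaces 6 (2018).
* [L3] J. Lohkamp, *Potential theory on minimal hypersurfaces I: Singularities as Martin boundaries*, arXiv:1810.03153.
* [L4] J. Lohkamp, *Potential theory on minimal hypersurfaces II: Hardy structures and Schrödinger operators*, arXiv:1810.03154.
* [LW] Y. Li, Z. Wang, *Minimal hypersurfaces for generic metrics in dimension 8*, arXiv:2205.01047.
* [MS] J. Michael, L. Simon, *Sobolev and mean-value inequalities on generalized submanifolds of $\mathbb R^n$*, Comm. Pure Appl. Math. 26 (1973).
* [NV] A. Naber, D. Valtorta, *The singular structure and regularity of stationary varifolds*, J. Eur. Math. Soc. 22 (2020).
* [SS] R. Schoen, L. Simon, *Regularity of stable minimal hypersurfaces*, Comm. Pure Appl. Math. 34 (1981).
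* [SY] R. Schoen, S.-T. Yau, *Harmonic maps and the topology of stable hypersurfaces and manifolds with non-negative Ricci curvature*, Comment. Math. Helv. 51 (1976).
* [W] Z. Wang, *Mean convex smoothing of mean convex cones*, arXiv:2202.07851.
* [Wi] N. Wickramasekera, *A sharp strong maximum principle and a sharp unique continuation theorem for singular minimal hypersurfaces*, Calc. Var. 51 (2014).
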